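\documentclass{amsart}
\usepackage[a4paper,hmargin=3.5cm,vmargin=4cm]{geometry}
\usepackage{amsfonts,amssymb}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\ptt}{{\tt p}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Lie}{\operatorname{Lie}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Flux, transcendence and Osserman's problem]
{Flux, transcendence and Osserman's problem on the Gauss map of minimal surfaces}
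\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Osserman proved in 1964 that the Gauss map of a complete non-flat minimal surface of finite total curvature in $\R^3$ omits at most three points. The sharp bound is conjectured to be two. We prove this, for any genus and any ends, when the flux vanishes. This solves the problem for algebraic null curves in $\C^3.$ We also prove the conjecture:
\begin{itemize}
\item for all surfaces whose Weierstrass data are defined over a number field;
\item for surfaces of genus $\gamma$ with more than $11(\gamma-1)$ ends, two of which have linearly independent flux vectors.
\end{itemize}
The general case is not settled here.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the way in which the period problem restricts the Gauss map of a complete minimal surface of finite total curvature. For background we refer to Osserman's book \cite{O2}. All surfaces are connected and orientable.

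The central result is the following (see Corollary \ref{co:AB}):

\begin{quote}
{\bf Theorem A.} {\em Let $X:\Ncal\to\R^3$ be a complete non-flat conformal minimal immersion with finite total curvature and vanishing flux. Then the Gauss map of $X$ omits at most two points of $\Sp.$ This bound is sharp.}
\end{quote}

The flux of $X$ vanishes exactly when $X$ is the real part of a null holomorphic curve. So Theorem A gives the optimal Picard theorem for the Gauss map of properly immersed algebraic null curves in $\C^3.$

Fujimoto \cite{Fu} showed that the Gauss map of a complete non-flat minimal surface in $\R^3$ omits at most four points. Alarc\'on, Fern\'andez and L\'opez \cite{AFL} showed that every open Riemann surface carries a complete minimal immersion in $\R^N$ whose non-degenerate Gauss map omits $N$ hyperplanes in general position, and that its flux can be chosen at will. In their setting neither the conformal structure nor the flux is an obstruction. We shall see that both become obstructions when the total curvature is finite and three points are to be omitted.

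Under finite total curvature, Osserman \cite{O1} proved that at most three points are omitted, and he asked whether three can occur \cite[\S9]{O2}. The expected negative answer is known as Osserman's conjecture. Examples omitting two points are plentiful \cite{MS}. A surface omitting three points must have positive genus \cite{O1} and total curvature at most $-20\pi$ \cite{WX,Fa}, and its ends must be embedded if its genus is one; see \cite{KKM} and the survey \cite{Ka}. A proof of the conjecture was announced in the 2016 preprint \cite{JM}, but the later literature treats the problem as open \cite{KW,Ma,Kat}, and nothing from \cite{JM} is used here.

Our proof of Theorem A is short. Three omitted values produce a holomorphic 1-form on the compactified surface. Multiplied by a suitable coordinate of the null curve, it becomes a form with simple poles whose residues are all negative, which is impossible.

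When the flux is not zero, the period problem only says that certain periods are purely imaginary. W\"ustholz's analytic subgroup theorem \cite{W} can sometimes turn this into exactness up to logarithmic terms, and that is enough for the residue argument. We obtain (see Corollary \ref{co:AB}):

\begin{quote}
{\bf Theorem B.} {\em Osserman's conjecture holds for every surface whose Weierstrass data are defined over the field $\Qb$ of algebraic numbers.}
\end{quote}

We also show that a counterexample with many ends must have its conformal structure defined over $\Qb.$ This leads to statements with purely geometric hypotheses (see Corollary \ref{co:C}):

\begin{quote}
{\bf Theorem C.} {\em Consider the complete non-flat minimal immersions $X:\Ncal\to\R^3$ of finite total curvature which satisfy one of the following conditions, where $\gamma$ is the genus of $\Ncal$:
\begin{itemize}
\item $X$ has more than $11(\gamma-1)$ ends,
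\item the total curvature of $X$ is less than $-48\pi(\gamma-1),$ or
\item $\Ncal$ is defined over $\Qb.$
\end{itemize}
If two ends of such an $X$ have linearly independent flux vectors, then its Gauss map omits at most two points. With no assumption on the flux, the triples omitted by such immersions form a null set in $(\Sp)^3.$}
\end{quote}

Two catenoidal ends with non-parallel axes are enough for the first assertion. Tori always satisfy the first condition, and for them we can say more (see Corollary \ref{co:D}):

\begin{quote}
{\bf Theorem D.} {\em The Gauss map of a complete non-flat minimal surface of genus one and finite total curvature never omits three points with algebraic coordinates. Up to isometries of $\Sp,$ at most countably many triples are omitted by such surfaces.}
\end{quote}

These results fall short of the full conjecture, even in genus one. Remark \ref{re:open} explains what is missing.

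Some of the tools have precedents. Lemma \ref{lem:trans} extends to poles of any order a known fact on differentials of the third kind, due to Waldschmidt and used by Scholl \cite{Sc}. The device of pairing an algebraic group with its complex conjugate appears in \cite{BK}. Braden \cite{Br} applied W\"ustholz's theorem to the period conditions of spectral curves. Lemma \ref{lem:planar} was suggested by the theorem of Montiel and Ros \cite{MR} on holomorphic maps whose branch values lie on an equator.

Section \ref{sec:preli} fixes the notation and states the results that we quote. Section \ref{sec:res} contains the residue argument (Lemma \ref{lem:res}). In Section \ref{sec:main} we prove the rigidity of surfaces with many ends, and then Theorem \ref{th:main}, from which Theorems A to D are deduced.

\section{Preliminaries}\label{sec:preli}

We write $\langle\cdot,\cdot\rangle$ for the complex bilinear extension to $\C^3$ of the Euclidean product, and we regard $\Qb$ as a subfield of $\C.$

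Let $\Sigma$ be a compact Riemann surface, $E\subset\Sigma$ a non-empty finite set, and $\Ncal=\Sigma-E.$ We say that $\Ncal$ is {\em defined over $\Qb$} if $\Sigma$ is the set of complex points of a smooth projective curve over $\Qb$ and $E$ consists of $\Qb$-points. A meromorphic function or 1-form is {\em defined over $\Qb$} if it comes from a rational one on such a curve. If a non-zero meromorphic function or 1-form has its divisor supported on $\Qb$-points, then it is a constant multiple of one defined over $\Qb.$

We use three published results.

\begin{enumerate}[{\rm (F1)}]
\item If all branch values of a non-constant meromorphic function $g$ on $\Sigma$ lie in $\Qb\cup\{\infty\},$ then $\Sigma$ and $g$ are defined over $\Qb$ \cite[\S4.6]{Sz}.

\item Let $\mathfrak m$ be an effective divisor with support $E,$ and let $\Omega(\mathfrak m)$ be the space of meromorphic 1-forms with poles bounded by $\mathfrak m.$ The generalized Jacobian $G$ of $(\Sigma,\mathfrak m)$ is a connected commutative algebraic group, which is an extension of the Jacobian $J$ of $\Sigma$ by a connected linear group. There is a morphism $\Ncal\to G$ which identifies the invariant 1-forms on $G$ with $\Omega(\mathfrak m).$ The kernel of $\exp:\Lie G=\Omega(\mathfrak m)^*\to G$ consists of the functionals $\int_\sigma,$ $\sigma\in H_1(\Ncal,\Z).$ The groups and morphisms are defined over $\Qb$ if $\Ncal$ is \cite[Chapter V]{Se}.

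\item (Analytic subgroup theorem.) Let $G$ be a connected commutative algebraic group over $\Qb,$ and let $\ell$ be a linear form on $\Lie G$ defined over $\Qb.$ If $\ell(x)=0$ and $\exp x\in G(\Qb),$ then there is a connected algebraic subgroup $H\subset G$ with $x\in\Lie H\subset\ker\ell.$ See \cite{W} and \cite[Chapter 6]{HW}.
\end{enumerate}
Here $\Lie$ always denotes the complex Lie algebra.

Let $\varphi$ and $\psi$ be meromorphic 1-forms with poles in $E$ and no residues. They define classes $[\varphi],[\psi]\in H^1(\Sigma,\C).$ Let $F_P$ be a primitive of $\varphi$ near $P\in E,$ and let $\Sigma_\epsilon$ be the complement of small coordinate discs $\{|t|<\epsilon\}$ centered at the points of $E.$ For $\hat\psi\in\{\psi,\overline\psi\}$ one has
\begin{equation}\label{eq:stokes}
\int_{\Sigma_\epsilon}\varphi\wedge\hat\psi=[\varphi]\cdot[\hat\psi]-\sum_{P\in E}\oint_{|t|=\epsilon}F_P\,\hat\psi,
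\end{equation}
where the dot is the cup product. To see this, subtract from $\varphi$ and $\hat\psi$ the differentials of their local primitives multiplied by cut-off functions, and apply Stokes' theorem. In particular,
\begin{equation}\label{eq:bilinear}
[\varphi]\cdot[\psi]=2\pi i\sum_{P\in E}\Res_P(F_P\psi).
\end{equation}

\subsection{Minimal surfaces omitting three values}\label{sec:min}

Let $X:\Ncal\to\R^3$ be a complete non-flat conformal minimal immersion of finite total curvature. Its {\em Weierstrass data} are the 1-forms $\Phi=(\Phi_1,\Phi_2,\Phi_3):=2\partial_zX.$ They satisfy $\langle\Phi,\Phi\rangle=0,$ and $\Phi$ never vanishes on $\Ncal.$ By \cite[\S9]{O2}, $\Ncal=\Sigma-E$ as above, $\Phi$ is meromorphic on $\Sigma,$ and it has a pole of order $m_P+1\geq2$ at each end $P\in E.$ We set $m_P=-1$ for $P\in\Ncal.$ We write $\gamma$ for the genus of $\Sigma,$ $n$ for the number of ends, and $-4\pi d$ for the total curvature.

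The periods of $\Phi$ are purely imaginary:
\[
\int_\sigma\Phi=i\,\ptt_X(\sigma),\qquad \sigma\in H_1(\Ncal,\Z),
\]
where $\ptt_X:H_1(\Ncal,\Z)\to\R^3$ is the {\em flux map}. Its {\em rank} is the dimension of the real span of its image. The {\em flux vector} of an end $P$ is $2\pi\Res_P\Phi\in\R^3.$

Each null line $\C v\subset\C^3$ determines an oriented real plane, and so a unit normal. This identifies the conic of null lines conformally with $\Sp,$ and it identifies $[\Phi]$ with the Gauss map. A real vector $u$ satisfies $\langle u,v\rangle=0$ if and only if it is parallel to that normal.

\begin{remark}\label{re:standing}
From here to the end of the proof of Theorem \ref{th:main}, we assume that the Gauss map of $X$ omits three distinct points $N_0,N_1,N_\infty\in\Sp.$
\end{remark}

Start from the parametrization $(1-t^2,i(1+t^2),2t)$ of the conic and act on it by $SL(2,\C).$ We obtain a parametrization $V(t)=V_0+tV_1+t^2V_2,$ with $V(\infty):=V_2,$ such that $V(a)$ corresponds to $N_a$ for $a\in\{0,1,\infty\}$ and
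\begin{equation}\label{eq:gram}
\langle V(s),V(t)\rangle=-2(s-t)^2.
\end{equation}
Both $\{V_0,V_1,V_2\}$ and $\{V(0),V(1),V(\infty)\}$ are bases of $\C^3.$ We can write
\[
\Phi=V(g)\,\omega,
\]
where $g$ is a meromorphic function of degree $d$ on $\Sigma$ and $\omega$ is a meromorphic 1-form with neither zeros nor poles on $\Ncal.$ Let $e_P$ be the local degree of $g$ at $P,$ and put
\[
E_0:=g^{-1}(\{0,1,\infty\})\subset E,\qquad S:=\{P\in\Sigma-E_0\;|\;P\in E\text{ or }e_P>1\}.
\]

For $a\in\{0,1\}$ set $g_a=g-a,$ $\omega_a=\omega$ and $W_a=V'(a).$ Set also $g_\infty=1/g,$ $\omega_\infty=g^2\omega$ and $W_\infty=V_1.$ Near a point $P\in g^{-1}(a)$ we have
\begin{equation}\label{eq:local}
\Phi=\big(V(a)+g_aW_a+O(g_a^2)\big)\,\omega_a,\qquad \ord_P\omega_a=-m_P-1.
\end{equation}
The vectors $V(a)$ and $W_a$ are linearly independent, and both are orthogonal to $V(a).$

\section{The Residue Lemma}\label{sec:res}

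We need two lemmas before the main one of this section. The first introduces the 1-form on which everything else rests.

\begin{lemma}\label{lem:eta}
The 1-form
\[
\eta:=\frac{(dg)^2}{g^2(g-1)^2\,\omega}
\]
is holomorphic on $\Sigma.$ More precisely,
\begin{equation}\label{eq:ordeta}
\ord_P\eta=\begin{cases}m_P-1&\text{if }P\in E_0,\\ 2e_P+m_P-1&\text{if }P\notin E_0.\end{cases}
\end{equation}
\end{lemma}
\begin{proof}
Near a point of $g^{-1}(a),$ $a\in\{0,1,\infty\},$ the definition gives
\begin{equation}\label{eq:omegaeta}
\omega_a\,\eta=\big(1+O(g_a)\big)\Big(\frac{dg_a}{g_a}\Big)^2.
\end{equation}
The right-hand side has a double pole, so the first case follows from \eqref{eq:local}. If $P\notin E_0,$ then $\ord_Pdg=e_P-1$ and $\ord_P\omega=-m_P-1,$ which gives the second case. All these orders are non-negative, since $m_P\geq1$ on $E$ and $m_P=-1$ on $\Ncal.$
\end{proof}

As $\eta$ has $2\gamma-2$ zeros, we recover the known facts that $\gamma\geq1$ and that
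\begin{equation}\label{eq:torus}
\text{if $\gamma=1,$ then $S=\emptyset,$ $E=E_0,$ and $m_P=1$ for all $P\in E.$}
\end{equation}

The second lemma is a general fact about algebraic curves.

\begin{lemma}\label{lem:trans}
Let $\varphi$ be a meromorphic 1-form on $\Sigma$ which is holomorphic on $\Ncal.$ Assume that $\Ncal$ and $\varphi$ are defined over $\Qb,$ and that all periods of $\varphi$ on $\Ncal$ are purely imaginary.

Then $\varphi=dF+\sum_kc_k\,dh_k/h_k,$ where $c_k\in\C,$ the functions $F$ and $h_k$ are meromorphic on $\Sigma$ and holomorphic on $\Ncal,$ and the $h_k$ have no zeros on $\Ncal.$
\end{lemma}
\begin{proof}
Choose $\mathfrak m$ with $\varphi\in\Omega(\mathfrak m),$ and let $G\to J$ be as in (F2). Let $\Lambda\subset\Lie G$ and $\Lambda_J\subset\Lie J$ be the kernels of the exponential maps, so that $\Lambda$ maps onto $\Lambda_J.$ We regard $\varphi$ as a linear form on $\Lie G.$

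Let $G'$ and $J'$ be the complex conjugate groups, which are also defined over $\Qb.$ Write $x\mapsto\bar x$ for the natural antilinear isomorphisms $\Lie G\to\Lie G'$ and $\Lie J\to\Lie J'.$ The formula
\[
\ell(x,\bar y):=\varphi(x)+\overline{\varphi(y)}
\]
defines a complex linear form on $\Lie(G\times G'),$ and it is defined over $\Qb.$ By hypothesis $\ell(\lambda,\bar\lambda)=0$ for all $\lambda\in\Lambda.$ Apply (F3) to $(\lambda,\bar\lambda)$ for each $\lambda$ in a finite generating set of $\Lambda,$ and add up the resulting subgroups. We get a connected algebraic subgroup $H\subset G\times G'$ with
\begin{equation}\label{eq:H}
\{(\lambda,\bar\lambda)\;|\;\lambda\in\Lambda\}\subset\Lie H\subset\ker\ell.
\end{equation}
Let $H_0\subset G$ be the identity component of $H\cap(G\times\{0\}).$

\begin{claim}\label{cl:onto}
$H_0$ maps onto $J.$
\end{claim}
\begin{proof}
The real span of the vectors $(\mu,\bar\mu),$ $\mu\in\Lambda_J,$ is $\{(x,\bar x)\;|\;x\in\Lie J\}.$ Their complex span is therefore the whole of $\Lie(J\times J').$ By \eqref{eq:H}, the map $H\to J\times J'$ is surjective. Its kernel has finitely many components, so $\pi_1(H)=\Lie H\cap(\Lambda\times\bar\Lambda)$ maps onto a subgroup of finite index in $\Lambda_J\times\bar\Lambda_J.$

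Let $\mu\in\Lambda_J.$ There are then $k\geq1$ and $\lambda_1,\lambda_2\in\Lambda$ such that $(\lambda_1,\bar\lambda_2)\in\Lie H,$ $\lambda_1$ projects to $k\mu,$ and $\lambda_2$ projects to $0.$ Subtracting $(\lambda_2,\bar\lambda_2)$ we get $\lambda_1-\lambda_2\in\Lie H_0.$ So the image of $\Lie H_0$ contains $\Lambda_J,$ and it equals $\Lie J.$
\end{proof}

By the claim, $G/H_0$ is a quotient of the linear group $\ker(G\to J).$ Being connected, commutative and linear, it is isomorphic to $\C^r\times(\C^*)^s$ as an algebraic group. By \eqref{eq:H}, $\varphi$ vanishes on $\Lie H_0.$ Hence $\varphi$ is the pull-back of an invariant 1-form on $\C^r\times(\C^*)^s$ by the morphism $\Ncal\to G\to G/H_0,$ and so it has the stated form.
\end{proof}

Define
\[
\w:=\sum_{P\in E_0}\frac{e_P^2}{m_P}\,V(g(P))\in\C^3.
\]
The three coordinates of $\w$ in the basis $\{V(0),V(1),V(\infty)\}$ are positive, so $\w\neq0.$

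\begin{lemma}\label{lem:res}
Let $u\in\R^3$ satisfy one of the following conditions:
\begin{enumerate}[{\rm (A)}]
\item $\langle u,\Phi\rangle$ is exact on $\Ncal.$
\item $\Ncal$ and $\langle u,\Phi\rangle$ are defined over $\Qb.$
\end{enumerate}

Then $\langle u,\w\rangle=0.$ In particular, the vectors satisfying {\rm (A)} or {\rm (B)} do not span $\R^3.$
\end{lemma}
\begin{proof}
In both cases we can write
\[
\langle u,\Phi\rangle=dF+\theta,
\]
where $F$ and $\theta$ are meromorphic on $\Sigma$ and holomorphic on $\Ncal,$ and $\theta$ has at most simple poles. In case (A) take $\theta=0,$ and in case (B) use Lemma \ref{lem:trans}. The function $F$ has a pole of order at most $m_P$ at each $P\in E.$ By \eqref{eq:ordeta}, the form $F\eta$ is holomorphic outside $E_0.$

Let $P\in E_0,$ and write $a=g(P),$ $e=e_P$ and $m=m_P.$ In a coordinate $z$ centered at $P$ we have $\eta=(cz^{m-1}+O(z^m))\,dz$ with $c\neq0.$ Equations \eqref{eq:local} and \eqref{eq:omegaeta} give
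\[
\langle u,\Phi\rangle=\Big(\frac{e^2}{c}\langle u,V(a)\rangle z^{-m-1}+O(z^{-m})\Big)dz.
\]
Since $m\geq1,$ the form $\theta$ is absorbed by the error term. Therefore
\[
F=-\frac{e^2}{cm}\langle u,V(a)\rangle z^{-m}+O(z^{1-m}),\qquad
\Res_P(F\eta)=-\frac{e^2}{m}\langle u,V(a)\rangle.
\]
The residue theorem for $F\eta$ now reads $\langle u,\w\rangle=0.$ The last assertion holds because $\w\neq0.$
\end{proof}

\section{Main Results}\label{sec:main}

To use case (B) of Lemma \ref{lem:res} under geometric hypotheses, we must know that $\Ncal$ is defined over $\Qb.$ This is the purpose of Lemma \ref{lem:rigid}. We first record what the period condition says at an embedded end.

\begin{lemma}\label{lem:ends}
There are $\kappa_0,\kappa_1,\kappa_\infty\in\C$ with the following property. Let $P\in E_0$ satisfy $m_P=1,$ put $a=g(P),$ choose a coordinate $t$ at $P$ with $t^{e_P}=g_a,$ and write
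\[
\omega_a=c_P\big(1+\kappa(P)t+O(t^2)\big)\frac{dt}{t^2}.
\]
If $e_P\geq2,$ then $\kappa(P)=0.$ If $e_P=1,$ then $\kappa(P)=\kappa_a$ and the flux vector of $P$ is not zero.
\end{lemma}
\begin{proof}
If $e_P\geq2,$ then $\Res_P\Phi=c_P\kappa(P)V(a)$ by \eqref{eq:local}. This vector is real and null, so it is zero.

If $e_P=1,$ then $\Res_P\Phi=c_P(\kappa(P)V(a)+W_a).$ This is a non-zero real vector orthogonal to $V(a).$ Hence $\kappa(P)V(a)+W_a\in\C N_a,$ and this determines $\kappa(P)$ in terms of $a.$
\end{proof}

\begin{lemma}\label{lem:rigid}
If $\Ncal$ is not defined over $\Qb,$ then $n\leq11(\gamma-1)$ and $d\leq12(\gamma-1).$
\end{lemma}
\begin{proof}
If $g(S)\subset\Qb,$ then (F1) shows that $\Sigma$ and $g$ are defined over $\Qb,$ and that $E\subset E_0\cup S$ consists of $\Qb$-points. So $g(P_0)$ is transcendental for some $P_0\in S.$

Choose a derivation $\delta$ of the field $\C$ with $\delta(g(P_0))\neq0.$ Extend it to $\C(g)$ by $\delta g=0.$ It then extends uniquely to the field $\C(\Sigma)$ of meromorphic functions, which is finite over $\C(g).$

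We can compute $\delta$ on Laurent expansions. Let $P\in\Sigma$ with $v:=g(P)\in\C,$ and let $t$ be a coordinate at $P$ with $t^{e_P}=g-v.$ Then
\begin{equation}\label{eq:delta}
\delta\Big(\sum_jb_jt^j\Big)=\sum_j\delta(b_j)t^j-\frac{\delta(v)}{e_P}\sum_jj\,b_jt^{j-e_P}.
\end{equation}
Indeed, the right-hand side is a derivation of the field $\C((t))$ of formal Laurent series. It extends $\delta|_\C$ and it kills $g=v+t^{e_P}.$ By uniqueness it agrees with $\delta$ on $\C(\Sigma).$ In the same way, at any $P\in g^{-1}(a)$ with $a\in\{0,1,\infty\},$ the derivation $\delta$ acts coefficientwise on expansions in a coordinate $t$ with $t^{e_P}=g_a.$

Define meromorphic functions on $\Sigma$ by
\[
y:=\frac{\omega}{dg},\qquad f_1:=\frac{\delta y}{y},\qquad f_{k+1}:=\delta f_k.
\]

\begin{claim}\label{cl:fk}
For every $k\geq1$:
\begin{enumerate}[{\rm (a)}]
\item $f_k$ is holomorphic on $\Sigma-S;$
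\item $f_k$ has a pole of order at most $ke_P$ at each $P\in S,$ with equality at $P_0;$
\item if $P\in E_0$ and $m_P=1,$ then $df_k=(\delta^k(\kappa(P))+O(t))\,dt$ near $P.$
\end{enumerate}
\end{claim}
\begin{proof}
If $P\notin E_0\cup S,$ then $y$ is a unit of $\C[[t]]$ and $e_P=1.$ By \eqref{eq:delta}, $\delta$ preserves $\C[[t]],$ so all $f_k$ are holomorphic at $P.$ If $P\in E_0,$ then $y$ is a power of $t$ times a unit, and $\delta$ acts coefficientwise. Again all $f_k$ lie in $\C[[t]].$ This proves (a).

Let $P\in S,$ and write $e=e_P,$ $m=m_P$ and $v=g(P).$ Then $y$ is $t^{-m-e}$ times a unit, and $m+e>0$ by the definition of $S.$ From \eqref{eq:delta} we get, by induction on $k,$
\[
f_k=(k-1)!\,\frac{m+e}{e}\,\delta(v)^k\,t^{-ke}+O(t^{1-ke}).
\]
This proves (b).

In the situation of (c), $y$ equals $c_P(1+\kappa(P)t+\cdots)$ times a rational multiple of a power of $t.$ So $f_1=\delta(c_P)/c_P+\delta(\kappa(P))t+O(t^2).$ Applying $\delta^{k-1}$ gives (c).
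\end{proof}

Choose $(\beta_1,\ldots,\beta_4)\in\C^4-\{0\}$ solving the three linear equations
\[
\sum_{k=1}^4\beta_k\,\delta^k(\kappa_a)=0,\qquad a\in\{0,1,\infty\},
\]
and set $\vartheta:=\sum_k\beta_k\,df_k.$ The $f_k$ have poles of different orders at $P_0,$ so $\vartheta\not\equiv0.$

Let $n_1$ and $n_2$ be the numbers of points of $E_0$ with $m_P=1$ and $m_P\geq2,$ respectively. By Lemma \ref{lem:ends} and (c), $\vartheta$ vanishes at the first $n_1$ points. Its divisor has degree $2\gamma-2,$ so (a) and (b) give
\begin{equation}\label{eq:n1}
n_1\leq2\gamma-2+\sum_{P\in S}(4e_P+1).
\end{equation}
The Riemann--Hurwitz formula for $g$ reads
\begin{equation}\label{eq:RH}
d=2\gamma-2+n_1+n_2-\sum_{P\in S}(e_P-1).
\end{equation}
Counting the zeros of $\eta$ with \eqref{eq:ordeta}, we have
\begin{equation}\label{eq:budget}
n_2+\sum_{P\in S-E}(2e_P-2)+\sum_{P\in S\cap E}2e_P\leq2\gamma-2.
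\end{equation}
On $S-E$ we have $e_P\geq2,$ hence $4e_P+1\leq\frac92(2e_P-2)$ and $3e_P+2\leq4(2e_P-2).$ On $S\cap E$ we have $4e_P+2\leq\frac92\cdot2e_P$ and $3e_P+2\leq4\cdot2e_P.$ Since $n=n_1+n_2+\#(S\cap E),$ formulas \eqref{eq:n1}, \eqref{eq:RH} and \eqref{eq:budget} yield
\[
n\leq2\gamma-2+n_2+\sum_{S-E}(4e_P+1)+\sum_{S\cap E}(4e_P+2)\leq\tfrac{11}2(2\gamma-2)
\]
and
\[
d\leq2(2\gamma-2)+n_2+\sum_{S}(3e_P+2)\leq6(2\gamma-2).\qedhere
\]
\end{proof}

The next lemma deals with planar ends. We need it only for tori.

\begin{lemma}\label{lem:planar}
Assume that $E=E_0,$ and that every end $P$ has $m_P=1$ and zero flux vector. Then $\ptt_X$ has rank at least two.
\end{lemma}
\begin{proof}
The forms $\varphi_j:=g^j\omega,$ $j=0,1,2,$ are the coordinates of $\Phi$ in the basis $\{V_j\},$ so they have no residues. Suppose that the rank is at most one. Then the classes $[\varphi_j]$ are complex multiples of a single class in $H^1(\Sigma,\R),$ and so $[\varphi_j]\cdot[\overline{\varphi_l}]=0$ for all $j$ and $l.$ We apply \eqref{eq:stokes} to the three terms on the right of
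\begin{equation}\label{eq:square}
4(\operatorname{Im}g)^2\,\omega\wedge\overline\omega=2\varphi_1\wedge\overline{\varphi_1}-\varphi_0\wedge\overline{\varphi_2}-\varphi_2\wedge\overline{\varphi_0}.
\end{equation}
Near an end, let $F_j=\sum_{k\geq-1}b_{j,k}t^k$ be a primitive of $\varphi_j.$ Then
\[
\oint_{|t|=\epsilon}F_j\,\overline{\varphi_l}=2\pi i\,b_{j,-1}\overline{b_{l,-1}}\,\epsilon^{-2}+O(\epsilon^2).
\]
The vector $(b_{j,-1})_j$ is proportional to $(1,0,0),$ $(1,1,1)$ or $(0,0,1),$ according as $g$ takes the value $0,$ $1$ or $\infty$ at the end. The Hermitian form $2|b_1|^2-b_0\overline{b_2}-b_2\overline{b_0}$ vanishes on these three vectors. So the terms in $\epsilon^{-2}$ cancel, and the integral of \eqref{eq:square} over $\Sigma_\epsilon$ tends to $0$ with $\epsilon.$ This forces $\operatorname{Im}g\equiv0,$ which is absurd because $g$ is not constant.
\end{proof}

We can now collect the restrictions on a surface omitting three values.

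\begin{theorem}\label{th:main}
Let $X:\Ncal\to\R^3$ be a complete non-flat conformal minimal immersion of finite total curvature whose Gauss map omits three points $N_0,N_1,N_\infty.$ Then
\begin{enumerate}[{\rm ({T}1)}]
\item $\ptt_X\neq0,$ and
\item $\Phi$ is not defined over $\Qb.$
\end{enumerate}
Assume in addition that $\Ncal$ is defined over $\Qb,$ which is automatic if $n>11(\gamma-1)$ or $d>12(\gamma-1).$ Then
\begin{enumerate}[{\rm ({T}1)}]
\setcounter{enumi}{2}
\item the flux vectors of the ends span at most a line,
\item if some end has non-zero flux vector, then $\ptt_X$ has rank at least two, and
\item if $N_0,N_1,N_\infty\in\Qb^3,$ then all ends have zero flux vector and $[\Phi_j]\cdot[\Phi_k]=0$ for all $j$ and $k.$
\end{enumerate}
\end{theorem}
\begin{proof}
If $\ptt_X=0,$ then every $u\in\R^3$ satisfies condition (A) of Lemma \ref{lem:res}. If $\Phi$ is defined over $\Qb,$ then so is its polar set $E,$ and the three coordinate vectors satisfy (B). Both cases contradict that lemma. This proves (T1) and (T2).

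The assertion about $n$ and $d$ is Lemma \ref{lem:rigid}. From now on let $\Ncal$ be defined over $\Qb.$ The divisors of $g$ and $\omega$ are supported on $E,$ and $g$ takes the value $1$ at a point of $E.$ Hence
\begin{equation}\label{eq:alg}
\text{$g$ is defined over $\Qb,$ and $\omega=c\,\omega^*$ with $c\in\C^*$ and $\omega^*$ defined over $\Qb.$}
\end{equation}
Let $\Acal\subset\C^3$ be the $\Qb$-span of $V_0,V_1,V_2.$ By \eqref{eq:gram}, the Gram matrix of the $V_j$ is rational and invertible. So inner products and determinants of vectors of $\Acal$ are algebraic, and $\Acal$ is closed under the cross product. By \eqref{eq:alg},
\begin{equation}\label{eq:B}
\text{if $c\in\Qb,$ then every $u\in\Acal\cap\R^3$ satisfies (B).}
\end{equation}
A dilation of $X$ multiplies $c$ by a positive number and does not affect (T3), (T4) or (T5).

\begin{claim}\label{cl:end}
If $r=\Res_P\Phi\neq0,$ then $r/|r|\in\Acal$ and $c/|r|\in\Qb.$
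\end{claim}
\begin{proof}
By \eqref{eq:alg}, $r=cr^*$ with $r^*\in\Acal.$ Since $r$ is real, $|r|^2=c^2\langle r^*,r^*\rangle.$ So $c/|r|$ is algebraic, and $r/|r|=(c/|r|)r^*\in\Acal.$
\end{proof}

Suppose that some end has non-zero flux vector, with unit direction $u.$ By the claim, $u\in\Acal,$ and after a dilation $c\in\Qb.$ If another end had a flux vector with unit direction $u'\neq\pm u,$ then $u,$ $u'$ and $u\times u'$ would all satisfy (B), by the claim and \eqref{eq:B}. If $\ptt_X$ had rank one, then $u$ would satisfy (B) and every real vector orthogonal to $u$ would satisfy (A). Lemma \ref{lem:res} excludes both situations. This proves (T3) and (T4).

Finally, let the $N_a$ have algebraic coordinates. Then $V(a)=\lambda_av_a$ with $v_a\in\Qb^3$ and $\lambda_a\in\C^*.$ For $a\neq b$ we have $\langle V(a),V(b)\rangle=-2,$ so $\lambda_a\lambda_b\in\Qb.$ Hence every $\lambda_a$ is algebraic, and $\Acal=\Qb^3.$ By (T2), applied to the dilations of $X,$
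\begin{equation}\label{eq:c}
\text{no positive multiple of $c$ is algebraic.}
\end{equation}
By Claim \ref{cl:end}, $\Phi$ has no residues. The number $[\Phi_j]\cdot[\Phi_k]$ is real, since both classes are purely imaginary. By \eqref{eq:bilinear} and \eqref{eq:alg}, it also belongs to $\pi c^2\,\Qb.$ If it were not zero, this would contradict \eqref{eq:c}. This proves (T5).
\end{proof}

\begin{corollary}\label{co:AB}
Let $X$ be a complete non-flat conformal minimal immersion in $\R^3$ of finite total curvature. If $\ptt_X=0,$ or if the Weierstrass data of $X$ are defined over $\Qb,$ then the Gauss map of $X$ omits at most two points. The bound is attained in both classes.
\end{corollary}
\begin{proof}
The bound follows from (T1) and (T2). For sharpness, take $\Ncal=\C-\{0\}$ and
\[
\Phi=\big(z^{-2}-z^2,\;i(z^{-2}+z^2),\;2\big)\,dz.
\]
This form is null, exact, nowhere zero and defined over $\Qb,$ and it has poles at $0$ and $\infty.$ The resulting surface is complete and has finite total curvature. Its Gauss map is $z^2$ in stereographic coordinates, so it omits $0$ and $\infty.$
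\end{proof}

\begin{corollary}\label{co:C}
Theorem C holds.
\end{corollary}
\begin{proof}
The first assertion is (T3). For the second, let $X$ be one of the immersions considered, and suppose that it omits three points. By Lemma \ref{lem:rigid} and \eqref{eq:alg}, the data $(\Ncal,g,\omega^*)$ are defined over $\Qb.$ So they range over a countable set up to isomorphism, and we may fix them.

By (T1) there is a cycle $\sigma$ for which the numbers $\rho_j:=\int_\sigma g^j\omega^*,$ $j=0,1,2,$ are not all zero. We have $i\,\ptt_X(\sigma)=c\sum_j\rho_jV_j,$ and so by \eqref{eq:gram}
\[
\langle V(t),i\,\ptt_X(\sigma)\rangle=-2c\,(\rho_0t^2-2\rho_1t+\rho_2).
\]
The roots $t_\pm(\sigma)\in\C\cup\{\infty\}$ of this quadratic depend only on the fixed data. Let $\nu:\C\cup\{\infty\}\to\Sp$ be the conformal map which sends $t$ to the normal determined by $V(t).$ It takes these two roots to the antipodal points $\pm\ptt_X(\sigma)/|\ptt_X(\sigma)|.$

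Up to isometries of $\Sp,$ the conformal maps which send two given points to antipodal points form a smooth one-parameter family. So the omitted triple $(\nu(0),\nu(1),\nu(\infty))$ lies in the image of a smooth map from a $4$-dimensional manifold, and this map depends only on the fixed data. Such an image is a null set in $(\Sp)^3.$
\end{proof}

\begin{corollary}\label{co:D}
Theorem D holds.
\end{corollary}
\begin{proof}
Let $X$ have genus one and omit three points. Since $n>0=11(\gamma-1),$ all of Theorem \ref{th:main} applies. The flux map has rank at least two. This is (T4) if some end has non-zero flux vector, and otherwise it follows from \eqref{eq:torus} and Lemma \ref{lem:planar}.

Suppose that the three points have algebraic coordinates. By (T5), $\ptt_X$ factors through $H_1(\Sigma,\Z).$ Let $\sigma_1,\sigma_2$ be a basis of this group. Up to sign, the numbers $[\Phi_j]\cdot[\Phi_k],$ $j\neq k,$ are the components of $\ptt_X(\sigma_1)\times\ptt_X(\sigma_2).$ They vanish by (T5), so the rank is at most one, a contradiction.

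For the countability, fix $(\Ncal,g,\omega^*)$ as in the previous proof. Since the rank is at least two, there are two cycles whose triples $(\rho_0,\rho_1,\rho_2)$ are linearly independent. They give two different pairs $\{t_+,t_-\},$ and $\nu$ sends each pair to antipodal points. A M\"obius transformation of the unit ball which sends two different diameters to diameters fixes the origin, and so it is an isometry. Therefore $\nu,$ and with it the omitted triple, is determined by $(\Ncal,g,\omega^*)$ up to isometry.
\end{proof}

\begin{remark}\label{re:open}
Two difficulties separate Theorem \ref{th:main} from the full conjecture. First, a surface with few ends for its genus may have transcendental moduli, and then Lemma \ref{lem:trans} is not available. Second, even if $\Ncal$ is defined over $\Qb,$ the period problem may be solved by transcendental values of the vectors $V_j$ or of the argument of $c.$ Eliminating these unknowns leads to non-linear relations between periods, and (F3) says nothing about those.
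\end{remark}

\end{document}
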